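\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\MI}{MI}

\title[Shannon-McMillan-Breiman theorem along balls]{Shannon-McMillan-Breiman theorem along balls\\ in hyperbolic groups, and property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a non-elementary hyperbolic group $\Gamma$, with an arbitrary word metric, act on a probability space preserving the measure. We refine a partition of finite Shannon entropy along the balls, or the spheres, of $\Gamma$, and prove the following about the normalized information functions.
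\begin{itemize}
\item In each residue class modulo a period which depends only on the metric, they converge in $L^1$, and almost surely along a set of radii of density one.
\item If the action has a spectral gap, they converge almost surely in each of these classes.
\item If $\Gamma$ does not have property (T), then for some weakly mixing action and some finite partition they diverge almost surely along every arithmetic progression.
\end{itemize}
Thus the Shannon-McMillan theorem along balls holds for every hyperbolic group, and the Shannon-McMillan-Breiman theorem holds for all ergodic actions exactly when the group has property (T). For free ergodic actions, the infimum of the limiting entropies over generating partitions is the Rokhlin entropy. The method also gives pointwise convergence of spherical averages in $L\log L$, in the same residue classes, for all actions.
\end{abstract}

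\maketitle

{\bf Keywords:} entropy equipartition, hyperbolic groups, spherical averages, spectral gap, property (T), Rokhlin entropy.

\section{Introduction}

\subsection{Shannon-McMillan-Breiman theorem for amenable groups}
Let a countable group $\Gamma$ act on a standard probability space $(X,\mu)$ by probability measure preserving (p.m.p.) maps. Let $\cP$ be a countable partition of $X$ with Shannon entropy $H(\cP)<\infty$. For a finite set $F\subset\Gamma$ put
\[
\cP^F=\bigvee_{g\in F}g\cP,\qquad I_\cP(F)(x)=-\log\mu\big(\cP^F(x)\big),
\]
where $\cP^F(x)$ is the atom containing $x$. Given a sequence of finite sets $F_n$, we are interested in the normalized information functions
\begin{equation}\label{Jn}
J_n=I_\cP(F_n)/|F_n| .
\end{equation}
For intervals in $\ZZ$, the Shannon-McMillan theorem gives convergence of $J_n$ in $L^1$, and Breiman's theorem gives convergence almost everywhere. Ornstein and Weiss \cite{OW83} and Lindenstrauss \cite{Li01} extended the pointwise theorem to suitable F{\o}lner sequences in amenable groups.

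\subsection{Variable finite sets and fixed finite sets}
For non-amenable groups, Nevo and Pogorzelski \cite{NP17,NP23} let the sets $F_n$ depend on a point of an auxiliary probability space. The main theorem of \cite{NP23} gives pointwise convergence in a hyperbolic group when the $F_n$ are the initial segments of a random almost geodesic. They point out in \cite[\S 1.2]{NP23} that no such theorem was known for a fixed sequence of sets not contained in an amenable subgroup, and in particular for metric balls. Even the convergence of $\int J_n\,d\mu$ was open.

We remove the auxiliary space, and settle this problem for balls and spheres in all word metrics on hyperbolic groups. Mean convergence always holds, up to a period. Pointwise convergence for all ergodic actions turns out to be equivalent to property (T).

\section{Main results}

Throughout, $\Gamma$ is a non-elementary hyperbolic group and $S$ is a finite symmetric generating set. We write $|g|$ for the word length, and $B_n$, $S_n$ for the ball and the sphere of radius $n$ about $e$. The sequence $(F_n)$ is either $(B_n)$ or $(S_n)$. For a function $f$ on $X$ we put $gf(x)=f(g^{-1}x)$.

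\subsection{Convergence of information along balls and spheres}
The free group shows that a period must be allowed. Let it act on $\ZZ/2\ZZ\times\{0,1\}^\Gamma$ by the parity of the word length and the Bernoulli shift. Let $\cP$ record the first coordinate and, when this is $0$, the bit at $e$. Along spheres, $J_n$ is then asymptotically alternating between $0$ and $\log 2$.

An action has a \emph{spectral gap} if $\|f-\int f\|_2^2\le C\sum_{s\in S}\|sf-f\|_2^2$ for some $C$ and all $f\in L^2$. Bernoulli shifts of $\Gamma$ and their factors have a spectral gap. So does every ergodic action, if $\Gamma$ has property (T).

\begin{Theorem}\label{thm:conv}
There are an integer $p\ge1$ and a normal subgroup $\Gamma_0$ of finite index in $\Gamma$, depending only on $(\Gamma,S)$, with the following property. For every p.m.p.\ action of $\Gamma$ and every countable partition $\cP$ with $H(\cP)<\infty$, there are $\Gamma_0$-invariant functions $h_n\in L^1$ with $h_{n+p}=h_n$ such that:
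\begin{enumerate}
\item[(a)] $J_n-h_n\to0$ in $L^1$;
\item[(b)] $\frac1N\sum_{n\le N}|J_n-h_n|\to0$ almost everywhere;
\item[(c)] if the action has a spectral gap, then $J_n-h_n\to0$ almost everywhere.
\end{enumerate}
\end{Theorem}

By (a), $H(\cP^{F_n})/|F_n|$ converges in each residue class modulo $p$. If $\Gamma_0$ acts ergodically, for instance if the action is weakly mixing, then $h_n$ is constant and equals this limit. By (b), for almost every $x$ we have $J_n(x)-h_n(x)\to 0$ along a set of radii of density one.

\subsection{Divergence of information, and property (T)}
The exceptional radii in (b) do occur, already for free groups and surface groups.

\begin{Theorem}\label{thm:div}
Suppose that $\Gamma$ does not have property (T). Then there are a weakly mixing p.m.p.\ action and a partition into two sets such that, along every infinite arithmetic progression, $I_\cP(B_n)/|B_n|$ diverges almost everywhere. The same holds for spheres, with a finite partition.
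\end{Theorem}

The two theorems together give the following.

\begin{Corollary}\label{cor:T}
For balls as well as for spheres, the following are equivalent.
\begin{enumerate}
\item $\Gamma$ has property (T).
\item For every ergodic p.m.p.\ action and every partition of finite entropy, $J_n$ converges almost everywhere in each residue class modulo $p$.
\item For every weakly mixing p.m.p.\ action and every finite partition, $J_n$ converges on a set of positive measure along some infinite arithmetic progression.
\end{enumerate}
\end{Corollary}

\subsection{Rokhlin entropy}
The Rokhlin entropy $h^{\mathrm{Rok}}$ of an ergodic action is the infimum of $H(\cP)$ over countable generating partitions. If the action is also essentially free and $\cP$ is generating, then Seward's inequality \cite[Thm.~1.5]{Se16} and subadditivity give $h^{\mathrm{Rok}}\le H(\cP^F)/|F|\le H(\cP)$ for every finite non-empty $F$. As in \cite{NP17,NP23}, taking limits and then infima identifies the limiting entropy.

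\begin{Corollary}
For an essentially free ergodic action and any $r$, the infimum of $\int h_r\,d\mu$ over generating partitions of finite entropy equals $h^{\mathrm{Rok}}$.
\end{Corollary}

\subsection{Ergodic theorems for balls and spheres}
In contrast with Theorem \ref{thm:div}, ordinary averages of bounded functions converge pointwise in every action.

\begin{Theorem}\label{thm:erg}
For every p.m.p.\ action and every $f\in L^1$, assertions (a), (b), (c) of Theorem \ref{thm:conv} hold with $|F_n|^{-1}\sum_{g\in F_n}gf$ in place of $J_n$. If $f\in L\log L$, then (c) holds without the spectral gap.
\end{Theorem}

\subsection{Earlier work}
On regular trees, Berger and Ye \cite{BY90,YB96} studied entropy rates, and proved equipartition in probability for ergodic fields invariant under all parity-preserving automorphisms. Almost sure results are known for tree-indexed Markov chains, see e.g.\ \cite{YY07}. We also recall work of Pogorzelski and Zimmermann on almost sure equipartition on regular trees under a quantitative mixing condition, which we have not been able to consult.

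Pointwise convergence of spherical averages is due to Nevo and Stein \cite{NS94} and Bufetov \cite{Bu02} for free groups, and to Bufetov, Klimenko and Series \cite{BKS} for a class of Fuchsian groups. For general hyperbolic groups and general actions, Ces\`aro convergence was proved in \cite{BKK} and \cite{BN15}. Mean convergence for Markovian averages is treated in \cite{BBR}.

We use the Markov operator method of Grigorchuk and Bufetov, and likelihood ratio bounds as in Algoet and Cover \cite{AC88}. The first part of Lemma \ref{lem:loops} is a form of the growth quasi-tightness of Arzhantseva and Lysenok \cite{AL02}; see \cite{GMM} for related finite index statements. The time delays in Lemma \ref{lem:delay} follow an idea of Ornstein, which Tao \cite{Ta15} used to disprove the $L^1$ pointwise ergodic theorem for free groups.

We treat word metrics only. The other hyperbolic metrics allowed in \cite{NP23} are not considered here.

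\section{Preliminaries}

\subsection{Hyperbolic geometry}
Put $d(g,h)=|g^{-1}h|$, $(g|h)_z=\frac12(d(z,g)+d(z,h)-d(g,h))$ and $(g|h)=(g|h)_e$. Fix an integer $\delta\ge1$ such that
\[
(g|h)_z\ge\min\{(g|k)_z,(k|h)_z\}-\delta\qquad\text{for all } g,h,k,z .
\]
The letter $C$ denotes constants which may change from line to line and never depend on $n$. We use three standard facts.
\begin{enumerate}
\item[(G1)] There are $\lambda>1$ and $c\ge1$ with $c^{-1}\lambda^n\le|S_n|\le|B_n|\le c\lambda^n$ for all $n$ \cite{Co93}.
\item[(G2)] There is $K$ such that for all $g,h$ some $a\in B_K$ satisfies $|gah|\ge|g|+|h|-K$ (see \cite{AL02}, \cite[\S 2]{GMM}).
\item[(G3)] If $0\le t\le(g|h)$ is an integer, then the points at time $t$ on geodesics from $e$ to $g$ and to $h$ are at most $4\delta$ apart.
\end{enumerate}
By (G3), if $(x|w)\ge|x|-L$, then $x$ lies within $L+4\delta+1$ of every geodesic from $e$ to $w$. By (G1) and (G3),
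\begin{equation}\label{shadow}
|\{g\in B_n:(g|h)\ge t\}|\le C\lambda^{n-t}\qquad(h\in\Gamma,\ t\ge0).
\end{equation}

\subsection{Information functions}
For finite $A,A',D\subset\Gamma$ we write $I(A)=I_\cP(A)$, $H(A)=\int I(A)$, and
\[
I(A\,|\,D)=I(A\cup D)-I(D),\qquad \iota(A;A'\,|\,D)=I(A\,|\,D)-I(A\,|\,A'\cup D).
\]
Note that $I(A|D)\ge0$ and $I(gA)=gI(A)$. The integral of $\iota(A;A'|D)$ is the conditional mutual information $\MI(A;A'|D)$; we omit $D$ if it is empty. We write $f\preceq f'$ if $\int(f-f')^+\le1$.

\begin{Lemma}\label{lem:info}
\begin{enumerate}
\item[(a)] $I(A|A'\cup D)\preceq I(A|D)$. Hence $\|\iota(A;A'|D)\|_1\le\MI(A;A'|D)+2$.
\item[(b)] If $\cP$ is finite, then $I(A|D)\preceq|A|\log|\cP|$.
\item[(c)] If $\cP$ refines $\cQ$ and $f=I_\cP(\{e\})-I_\cQ(\{e\})$, then $0\le I_\cP(A)-I_\cQ(A)\preceq\sum_{g\in A}gf$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Since $t^+\le\exp t$, it suffices to show that the exponential of the left side minus the right side has integral at most $1$. Let $a,a',b$ range over the atoms of $\cP^A,\cP^{A'},\cP^D$. In (a) the integral is at most $\sum\mu(a'\cap b)\mu(a|b)=1$. In (b) it is at most $|\cP|^{-|A|}\sum_{a,b}\mu(b)\le1$. In (c) it is at most
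\[
\sum_{(Q_g)}\mu\Big(\bigcap_{g\in A} gQ_g\Big)\prod_{g\in A}\ \sum_{P\in\cP,\,P\subset Q_g}\mu(P|Q_g)=1,
\]
where $(Q_g)$ ranges over $\cQ^{|A|}$.
\end{proof}

A sequence of integrable functions is \emph{null} if it tends to $0$ almost everywhere and in $L^1$. This is the case whenever the $L^1$-norms are summable. In particular, errors of bounded $L^1$-norm become null after division by $\lambda^n$.

\section{Markov operators on the graph of types}

\subsection{The graph of types}
Order $S$, and represent each element of $\Gamma$ by its lexicographically first geodesic word. Subwords of these normal forms are normal forms. The normal forms are recognized by a finite deterministic automaton \cite[Thm.~3.4.5, Cor.~2.5.2]{E92}. Let $q(y)$ be the state reached on reading $y$.

Deleting the last letter makes $\Gamma$ a rooted tree. Let $\Cone(y)$ consist of $y$ and its descendants. Each sphere is ordered lexicographically. Call two distinct elements of $S_t$ \emph{neighbours} if, for every $j\le t$, their ancestors in $S_j$ are at most $4\delta$ apart. By (G3),
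\begin{equation}\label{far}
(g|g')<t\quad\text{for } g\in\Cone(y),\ g'\in\Cone(y'),\text{ if } y\ne y'\in S_t\text{ are not neighbours.}
\end{equation}
The \emph{type} of $y$ is
\[
\tau(y)=\Big(q(y),\ \big\{(y^{-1}y',q(y')):\ y'\text{ a neighbour of }y,\ y'<y\big\}\Big).
\]
The set $V$ of types is finite. The earlier neighbours of a child $ys$ of $y$ are found among its earlier siblings and the children of the earlier neighbours of $y$. They are exactly those which lie within $4\delta$ of $ys$. So $\tau(y)$ and $s$ determine $\tau(ys)$, and we obtain a finite directed graph on $V$ with labelled edges $\tau(y)\xrightarrow{s}\tau(ys)$. Put $v_0=\tau(e)$. The label of a path is the product of the labels of its edges. Paths of length $n$ from a given vertex have distinct labels in $S_n$, and for the vertex $v_0$ these labels exhaust $S_n$.

A strongly connected component is \emph{maximal} if its adjacency matrix has spectral radius $\lambda$. By (G1), maximal components exist and no component has larger spectral radius. No path joins two different maximal components, since otherwise $|S_n|/\lambda^n$ would be unbounded (cf.\ \cite{CF10}).

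Let $N_n(v)\le c\lambda^n$ be the number of paths of length at most $n$ from $v$. There is $\lambda_1\in(1,\lambda)$ such that at most $C\lambda_1^n$ paths of length at most $n$ avoid the maximal components. In particular $N_n(v)\le C\lambda_1^n$ if no maximal component can be reached from $v$.

\subsection{Loops in a maximal component}
Fix a vertex $v$ of a maximal component $\cC$. Let $M$ be the set of labels of loops at $v$, including $e$. Let $\Lambda_v\le\Gamma\times\ZZ$ be generated by the pairs $(m,|m|)$ with $m\in M$.

\begin{Lemma}\label{lem:loops}
There is a finite set $E$ with $\Gamma=EME$. The group $\Lambda_v$ has finite index in $\Gamma\times\ZZ$.
\end{Lemma}

\begin{proof}
Let $M'$ be the set of labels of all paths in $\cC$. By strong connectivity, it suffices for the first claim to find a finite $E'$ such that $E'M'E'$ contains all sufficiently long $g\in\Gamma$.

Fix $g$. Take a path in $\cC$ of length $n$ from $v$, with label $m$, and an integer $0\le k\le n$. Split $m=m_1m_2$ after $k$ letters. By (G2), choose $a,b\in B_K$ such that $x=m_1ag$ and $w=xbm_2$ satisfy $|x|\ge k+|g|-K$ and $|w|\ge|x|+n-k-K$. Then
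\[
|w|\le n+|g|+2K,\qquad(m_1|w)\ge k-2K,\qquad(x|w)\ge|x|-K .
\]
Given $w$ and $k$, there are boundedly many possibilities for $m_1$ by (G3), and hence for $m$. By the Perron-Frobenius theorem there are at least $C^{-1}n\lambda^n$ pairs $(m,k)$, whereas $w$ takes at most $c\lambda^{n+|g|+2K}$ values. So for large $n$, some $w$ arises from two pairs $(m,k)$ and $(m',k')$ with $k'\ge k+|g|+3K$.

For these pairs $(m_1'|w)\ge k'-2K\ge|x|$. Therefore $(m_1|m_1')\ge k-2K-\delta$ and $(x|m_1')\ge|x|-K-\delta$. It follows that $m_1$ and $x$ lie within $K'=2K+5\delta+1$ of vertices $x_1$ and $x_2$ of the geodesic spelled by $m_1'$. If $|g|>K+2K'$, then $|x_2|>|x_1|$, so $x_1^{-1}x_2\in M'$. Thus $g=a^{-1}m_1^{-1}x\in B_{K+K'}M'B_{K'}$, which proves the first claim.

Let $\Gamma_v$ be the group generated by $M$. Then $\Gamma$ is a finite union of cosets of conjugates of $\Gamma_v$, so $\Gamma_v$ has finite index by B.~H.~Neumann's lemma. It remains to see that $\Lambda_v$ contains some $(e,j)$ with $j\ne0$. If not, there is a homomorphism $\chi:\Gamma_v\to\ZZ$ with $\chi(m)=|m|$ on $M$. Let $N\le\Gamma_v$ be normal of finite index in $\Gamma$. Write $g\in[N,N]$ as $amb$ with $a,b\in E$ and $m\in M$. Then $mba=a^{-1}ga\in[N,N]$, so $ba\in\Gamma_v$ and $|m|=-\chi(ba)$ is bounded. Hence $[N,N]$ is finite. This is impossible, since $\Gamma$ contains a non-abelian free group.
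\end{proof}

We now fix $p\ge1$ and a normal subgroup $\Gamma_0$ of finite index such that $\Gamma_0\times p\ZZ\subset\Lambda_v$ for every vertex $v$ of every maximal component.

\subsection{Convergence of subsolutions}
To treat the three modes of convergence together, we define for a sequence $a=(a_n)$ in $L^1(X)$
\[
[a]=\limsup_n\|a_n\|_1+\int\limsup_N\frac1N\sum_{n\le N}|a_n|\,d\mu+\int\limsup_n|a_n|\,d\mu ,
\]
\emph{where the last term is included only if the action has a spectral gap}. This is a monotone seminorm with values in $[0,\infty]$. It vanishes on null sequences, and $[a]\le3\limsup\|a_n\|_\infty$. For a $p$-periodic sequence $b$ we have
\begin{equation}\label{per}
\max_n\|b_n\|_1\le[b]\le(p+2)\max_n\|b_n\|_1 .
\end{equation}

Call $a$ \emph{tame} if $[a-b]=0$ for some $p$-periodic sequence $b$ of $\Gamma_0$-invariant integrable functions. Theorem \ref{thm:conv} says that $(J_n)$ is tame. Tame sequences form a vector space. It is preserved by $\Gamma$, by shifts of the index, and by multiplication by numerical sequences which converge in each residue class modulo $p$. By \eqref{per} and the completeness of $L^1$, it is closed with respect to $[\,\cdot\,]$.

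Let $\cC$ be a maximal component and $(r_v)$ a positive right eigenvector of its adjacency matrix. Give an edge $v\xrightarrow{s}w$ of $\cC$ the probability $r_w/(\lambda r_v)$, and let $\pi$ be the stationary distribution. We view a function $u$ on $\cC\times X$ as a family $u(v)$ of functions on $X$, and put
\[
(Tu)(v)=\sum_{v\xrightarrow{s}w\text{ in }\cC}\frac{r_w}{\lambda r_v}\;s\,u(w).
\]
The operator $T$ is positive, fixes constants, and preserves the integral with respect to $\pi\times\mu$.

\begin{Proposition}\label{prop:sub}
Let $u_n\ge0$ be integrable functions on $\cC\times X$ with $\sum_n\|(u_{n+1}-Tu_n)^+\|_1<\infty$. Then $(u_n(v))$ is tame for each $v\in\cC$. Moreover, $\psi_n=\exp(-u_n)$ satisfies
\begin{equation}\label{square}
\sum_n\|\psi_{n+j}(v)-g\psi_n(v)\|_2^2<\infty\qquad\text{for all }(g,j)\in\Gamma_0\times p\ZZ .
\end{equation}
\end{Proposition}

\begin{proof}
Put $\eps_n=u_{n+1}-Tu_n$. Since $\int\eps_n=\int u_{n+1}-\int u_n$ and $u_n\ge0$, we have $\sum\|\eps_n\|_1<\infty$.

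\emph{Step 1: square summability.} The function $\Phi(t)=t+\exp(-t)$ is $1$-Lipschitz on $[0,\infty)$, and $0<\Phi''\le1$ there. Hence
\[
\Phi(a)-\Phi(b)-\Phi'(b)(a-b)\ge\int_b^a(\Phi'(t)-\Phi'(b))\Phi''(t)\,dt=\tfrac12\big(\exp(-a)-\exp(-b)\big)^2 .
\]
Take $a=su_n(w)$ and $b=(Tu_n)(v)$, and average over the edges $v\xrightarrow{s}w$ and over $X$. The linear term vanishes. Replacing $Tu_n$ by $u_{n+1}$ costs at most $C\|\eps_n\|_1$, so for every edge of $\cC$
\[
\|s\psi_n(w)-\psi_{n+1}(v)\|_2^2\le C\Big(\int\Phi(u_n)-\int\Phi(u_{n+1})+C\|\eps_n\|_1\Big).
\]
The right side has bounded partial sums. Following a loop at $v$, we see that the series in \eqref{square} converges for $(g,j)=(m,|m|)$ with $m\in M$. The pairs $(g,j)$ for which it converges form a subgroup of $\Gamma\times\ZZ$. This subgroup contains $\Lambda_v$, and \eqref{square} follows.

Apply this to $u_n=T^nf$ with $f\geq0$ bounded. It gives $\sum_n\|T^n(f-T^pf)\|_2^2<\infty$. Adding constants, we conclude that
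\begin{equation}\label{cob}
T^n(f-T^pf)\text{ is null for every bounded }f .
\end{equation}

\emph{Step 2: mean and Ces\`aro convergence.} Given $\eta>0$, choose $k$ with $\sum_{j\ge k}\|\eps_j\|_1<\eta$. By the mean ergodic theorem for $T^p$, we can write $u_k=f_0+(f_1-T^pf_1)+f_2$ with $T^pf_0=f_0$, $f_1$ bounded and $\|f_2\|_1<\eta$. For $n\ge k$,
\[
|u_n-T^{n-k}f_0|\le|T^{n-k}(f_1-T^pf_1)|+\Big(T^{n-k}|f_2|+\sum_{j=k}^{n-1}T^{n-1-j}|\eps_j|\Big).
\]
The first term is null by \eqref{cob}. The bracket has $L^1$-norm at most $2\eta$. Its Ces\`aro averages are bounded by $\frac1N\sum_{i\le N}T^i\big(|f_2|+\sum_{j\ge k}|\eps_j|\big)$. By Hopf's ergodic theorem, these converge almost everywhere to a function of integral at most $2\eta$.

The sequence $T^{n-k}f_0$ is $p$-periodic. Letting $\eta\to0$, we obtain a $p$-periodic sequence $b_n$ for which the first two terms of $[u(v)-b(v)]$ vanish. By \eqref{square}, $b_n(v)$ is $\Gamma_0$-invariant.

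\emph{Step 3: the spectral gap.} Put $d_n=|\psi_n(v)-\exp(-b_n(v))|$. Then $\|d_n\|_2\to0$, and $\sum\|gd_n-d_n\|_2^2<\infty$ for $g\in\Gamma_0$. Let $D_n=\sum_ig_id_n$, where the $g_i$ represent the cosets $\Gamma/\Gamma_0$ and $g_1=e$. Then $\sum\|sD_n-D_n\|_2^2<\infty$ for all $s\in S$. If the action has a spectral gap, it follows that $\sum\|D_n-\int D_n\|_2^2<\infty$. As $\int D_n\to0$, we get $d_n\le D_n\to0$ almost everywhere. Hence $u_n(v)-b_n(v)\to0$ almost everywhere.
\end{proof}

\section{Asymptotic independence of separated sets}

Proposition \ref{prop:sub} will control cones whose type lies in a maximal component. To assemble a ball from such cones, we need to know that sets lying in different directions share little information. This holds in every action.

\begin{Lemma}\label{lem:indep}
Let $\ell\ge0$ and $z\in\Gamma$ with $|z|>\ell+K+\delta$. Let $U_n,U_n'\subset B_n$ be disjoint. Suppose that $(g|h)\le\ell$ for $g\in U_n$, $h\in U_n'$, and that $(g|z)\le\ell$ for $g\in U_n\cup U_n'$. Then
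\[
\sum_n\lambda^{-n}\MI(U_n;U_n')<\infty .
\]
\end{Lemma}

\begin{proof}
We pack translates of these pairs, at many scales, into one large ball. Put $L_1=K+|z|$ and $L_2=L_1+\ell+\delta$. Fix $N$, and for $n\le N$ write $m=N-n$.

\emph{The translates.} For $y'\in S_m$, use (G2) to choose $y=y'az^{-1}$ with $a\in B_K$ and $|y|\ge m+|z|-K$. Then $d(y,y')\le L_1$ and $(y^{-1}|z)\ge|z|-K>\ell+\delta$. By hyperbolicity, $(y^{-1}|g)\le\ell+\delta$ for $g\in U_n\cup U_n'$. Consequently
\begin{equation}\label{config}
(yg|y)=|y|-(y^{-1}|g)\ge m-L_2\qquad(g\in U_n\cup U_n').
\end{equation}
Also $(yg|yh)\le|y|+(g|h)\le m+L_2$ for $g\in U_n$, $h\in U_n'$.

Let $y'$ range over a maximal $D$-separated subset of $S_m$, where $D$ is a large constant. We obtain a set $Y_n$ of at least $C^{-1}\lambda^m$ elements $y$, with $(y_1|y_2)<m-L_2-2\delta$ for distinct $y_1,y_2\in Y_n$. By \eqref{config}, points of $y_1(U_n\cup U_n')$ and of $y_2(U_n\cup U_n')$ then have Gromov product less than $m-L_2$, and in particular are distinct. So the sets
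\begin{equation}\label{family}
yU_n,\quad yU_n'\qquad(y\in Y_n)
\end{equation}
are disjoint subsets of $B_{N+L_1}$, and points in different sets have Gromov product at most $m+L_2$.

\emph{Merging.} Fix an integer $t>2L_2+2\delta$, and let $n\le N$ increase through one residue class modulo $t$. Start from the partition of $B_{N+L_1}$ into singletons. At stage $n$, for each $y\in Y_n$, merge all classes which meet $y(U_n\cup U_n')$. We claim that after this stage, distinct points of a class have Gromov product at least $m-L_2-2\delta$.

Indeed, before this stage they have product at least $m+t-L_2-2\delta>m+L_2$, by induction. So an old class meets at most one of the sets \eqref{family}. By \eqref{config}, each point $g$ of the new class attached to $y$ satisfies $(g|y)\ge m-L_2-\delta$. The claim follows.

Consider the sum of $H(Z)$ over all classes $Z$. It is non-negative, and initially equals $|B_{N+L_1}|H(\cP)$. For $y\in Y_n$, first merge the classes meeting $yU_n$ into a set $Z$, and those meeting $yU_n'$ into a set $Z'$. This does not increase the sum. Merging $Z$ with $Z'$ then lowers it by $\MI(Z;Z')\ge\MI(U_n;U_n')$. Adding over the $t$ residue classes, we get
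\[
\sum_{n\le N}C^{-1}\lambda^{N-n}\MI(U_n;U_n')\le t\,|B_{N+L_1}|H(\cP).
\]
Divide by $\lambda^N$ and let $N\to\infty$.
\end{proof}

\begin{Proposition}\label{prop:cut}
Let $\cP$ be finite, and let $A_n,A_n',D_n\subset B_n$. Suppose that $(a|a')\le L$ for all $n$ and all $a\in A_n$, $a'\in A_n'$. Then $\lambda^{-n}\iota(A_n;A_n'|D_n)$ is null.
\end{Proposition}

\begin{proof}
Fix $j\ge1$ and an integer $\ell>L+j\delta$. Join two points of $B_n$ if their Gromov product is at least $\ell$. By hyperbolicity, no path with between $1$ and $j$ steps leads from $A_n$ to $A_n'$. For some $i\in\{1,\dots,j\}$, at most $|B_n|/j$ points are at graph distance exactly $i$ from $A_n$.

Fix $z$ with $|z|>\ell+K+\delta$. Let $\Theta_n\subset B_n$ consist of those points, of the points of $B_\ell$, and of the points $g$ with $(g|z)>\ell$. By \eqref{shadow},
\[
\limsup_n\lambda^{-n}|\Theta_n|\le c/j+C\lambda^{-\ell},
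\]
with $C$ independent of $j$ and $\ell$. Split $B_n\setminus\Theta_n$ into the set $U_n$ of points at graph distance less than $i$ from $A_n$, and the remaining set $U_n'$. These sets satisfy the hypotheses of Lemma \ref{lem:indep}.

A bar will denote removal of $\Theta_n$. Then $\bar A_n\subset U_n$ and $\bar A_n'\subset U_n'$; for the latter, note that $A_n\cap A_n'\subset B_L$. By the chain rule,
\[
\MI(\bar A_n;\bar A_n'\,|\,\bar D_n)\le\MI\big(\bar A_n\cup(\bar D_n\cap U_n);\ \bar A_n'\cup(\bar D_n\cap U_n')\big)\le\MI(U_n;U_n').
\]
So $\lambda^{-n}\iota(\bar A_n;\bar A_n'|\bar D_n)$ is null, by Lemmas \ref{lem:indep} and \ref{lem:info}(a).

The function $\iota$ is a signed sum of four information functions. By Lemma \ref{lem:info}(b), putting $\Theta_n$ back changes each of them by at most $|\Theta_n|\log|\cP|$, up to an error of $L^1$-norm at most $1$. Finally, let $j$ and $\ell$ tend to infinity.
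\end{proof}

\section{Proofs of the convergence theorems}

\subsection{From maximal components to the whole group}

\begin{Proposition}\label{prop:glue}
Let $\kappa_n(v)\ge0$, for $v\in V$ and $n\ge0$, be integrable functions on $X$ such that:
\begin{enumerate}
\item[(i)] $\kappa_n(v)\preceq CN_n(v)$;
\item[(ii)] $\int\big(\kappa_{n+1}(v)-\sum_{v\xrightarrow{s}w}s\kappa_n(w)\big)^+\le C$;
\item[(iii)] for each $t$, the sequence $\lambda^{-n}\big(\kappa_n(v_0)-\sum_{y\in S_t}y\kappa_{n-t}(\tau(y))\big)$ is null.
\end{enumerate}
Then $a_n=\lambda^{-n}\kappa_n(v_0)$ is tame, and $ga_n-a_n\to0$ almost everywhere for every $g\in\Gamma_0$.
\end{Proposition}

\begin{proof}
On a maximal component $\cC$ put $u_n(v)=\kappa_n(v)/(\lambda^nr_v)$. If an edge leaves $\cC$ and ends at $w$, then no maximal component can be reached from $w$, so $\|\kappa_n(w)\|_1\le C\lambda_1^n$ by (i). By (ii), Proposition \ref{prop:sub} applies, and $(u_n(v))$ is tame. By (i), this sequence is bounded at almost every point. So \eqref{square} gives $gu_n(v)-u_n(v)\to0$ almost everywhere for $g\in\Gamma_0$.

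Let $S_t'$ be the set of $y\in S_t$ whose type lies in a maximal component. For $y\in S_t\setminus S_t'$, either the path from $v_0$ to $\tau(y)$ has avoided the maximal components, or none of them can be reached from $\tau(y)$. Thus
\[
\sum_{y\in S_t\setminus S_t'}N_{n-t}(\tau(y))\le C\lambda_1^t\lambda^{n-t}+C|S_t|\lambda_1^{n-t}.
\]
By (i) and (iii),
\begin{equation}\label{decomp}
\Big|a_n-\lambda^{-t}\sum_{y\in S_t'}r_{\tau(y)}\,y\,u_{n-t}(\tau(y))\Big|\le C(\lambda_1/\lambda)^t+\text{a null sequence},
\end{equation}
with $C$ independent of $t$. Since $\Gamma_0$ is normal, the finite sum has both of the asserted properties. Let $t\to\infty$.
\end{proof}

\begin{Lemma}\label{lem:dom}
For $0\le f\in L^1$ we have $\big[(\lambda^{-n}\sum_{g\in B_n}gf)_n\big]\le C\|f\|_1$.
\end{Lemma}

\begin{proof}
Take $v$, $M$, $E$ as in Lemma \ref{lem:loops}, so that $B_n\subset E(M\cap B_{n+L})E$ for a constant $L$. Regard $\tilde f=\sum_{b\in E}bf$ as a function on $\cC\times X$, and put $w_j=(T^j\tilde f)(v)$. A loop of length $j$ has probability $\lambda^{-j}$. Hence
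\[
\lambda^{-n}\sum_{g\in B_n}gf\le\sum_{a\in E}a\sum_{j\le n+L}\lambda^{j-n}w_j .
\]
The sequence $w$ is tame by Proposition \ref{prop:sub}, and $\|w_j\|_1\le C\|f\|_1$. So $[w]\le C\|f\|_1$ by \eqref{per}. Convolution with a geometric sequence increases each term of $[\,\cdot\,]$ by at most a constant factor.
\end{proof}

\subsection{Ergodic averages}
\begin{proof}[Proof of Theorem \ref{thm:erg}]
Let $f\ge0$ be bounded. Let $\kappa_n(v)$ be the sum of $gf$ over the labels $g$ of the paths from $v$ of length $n$ (for spheres) or at most $n$ (for balls). Conditions (i)--(iii) are immediate, so $\lambda^{-n}\sum_{g\in F_n}gf$ is tame. By Lemma \ref{lem:dom} and approximation, this holds for all $f\in L^1$. Taking $f=1$, we see that
\begin{equation}\label{count}
\lambda^{-n}|F_n|\text{ has a positive limit in each residue class modulo }p .
\end{equation}
This proves the first assertion.

For the second we use the theorem of Bowen and Nevo \cite[Thm.~1.1]{BN15}: the maximal operator of the ball averages is bounded on $L^2$, and from $L\log L$ to $L^1$. By (G1) it dominates the spherical maximal operator. It therefore suffices to treat bounded $f\ge0$.

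For $u\in L^2(\cC\times X)$, the function $|(T^nu)(v)|$ is at most a constant times the average of $\sum_w|u(w)|$ over $B_n$. So $u\mapsto\sup_n|T^nu|$ is bounded on $L^2$. By \eqref{cob} and the mean ergodic theorem, $T^{pn}u$ converges almost everywhere for a dense set of $u$, and hence for all $u\in L^2$. In the present case, the functions $u_n$ in the proof of Proposition \ref{prop:glue} are bounded and satisfy $\sum\|u_{n+1}-Tu_n\|_\infty<\infty$. Thus they converge almost everywhere in each residue class, and \eqref{decomp} finishes the proof.
\end{proof}

\subsection{Information functions}
\begin{proof}[Proof of Theorem \ref{thm:conv}]
First let $\cP$ be finite. Let $D(y)$ be the union of the cones of the neighbours $y'<y$ of $y$. For $n\ge|y|$ define $\kappa$ by
\[
y\,\kappa_{n-|y|}(\tau(y))=I\big(\Cone(y)\cap F_n\ \big|\ D(y)\cap F_n\big).
\]
This is well defined, because the translates by $y^{-1}$ of the two sets depend only on $\tau(y)$ and $n-|y|$. We have $\kappa_n(v_0)=I(F_n)$. Condition (i) is Lemma \ref{lem:info}(b).

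For (ii), let $n>|y|$ and let $y_1<y_2<\cdots$ be the children of $y$. By the chain rule, the right side above equals
\[
\sum_iI\Big(\Cone(y_i)\cap F_n\ \Big|\ \Big(D(y)\cup\bigcup_{j<i}\Cone(y_j)\Big)\cap F_n\Big),
\]
plus, for balls, a non-negative term of integral at most $H(\cP)$ which accounts for $y$ itself. The $i$-th conditioning set contains $D(y_i)\cap F_n$. So (ii) follows from Lemma \ref{lem:info}(a).

For (iii), the chain rule gives
\[
I(F_n)=\sum_{y\in S_t}I\Big(\Cone(y)\cap F_n\ \Big|\ \bigcup_{y'\in S_t,\ y'<y}\Cone(y')\cap F_n\Big)+\text{a term of $L^1$-norm at most }|B_t|H(\cP).
\]
By \eqref{far} and Proposition \ref{prop:cut}, the cones of the non-neighbours of $y$ can be dropped from the conditioning, with an error that is null after division by $\lambda^n$. This is (iii).

Proposition \ref{prop:glue} and \eqref{count} now show that $(J_n)$ is tame. They also show that
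\begin{equation}\label{inv}
gJ_n-J_n\to0\text{ almost everywhere, for $g\in\Gamma_0$ and $\cP$ finite.}
\end{equation}

For a general $\cP$, choose a finite coarsening $\cQ$ with $H(\cP)-H(\cQ)<\eta$. By Lemmas \ref{lem:info}(c) and \ref{lem:dom}, the sequence $(I_\cP(F_n)-I_\cQ(F_n))/|F_n|$ has seminorm at most $C\eta$. Since the space of tame sequences is closed, $(J_n)$ is tame.
\end{proof}

\section{Divergence in the absence of property (T)}

We construct an invariant random forest on $\Gamma$, and colour its components by independent fair bits. Every edge inside $B_n$ then saves one bit of information. A ball of given radius will contain few edges on average. Nevertheless, the balls of suitable random radii will contain many. In this section the constants $C$ depend only on $(\Gamma,S)$.

\subsection{A forest}
By \eqref{shadow} and (G1), there is an integer $R_0$ such that $|\{g\in S_k:(g|h)>R_0\}|\le|S_k|/4$ for all $k$ and $h$. Put $R=R_0+2\delta$. For $k>R_0$, fix a maximal family $\cM_k$ of disjoint pairs $\{y,y'\}\subset S_k$ with $(y|y')\le R_0$. By maximality at most $|S_k|/4$ points are left over, so $|\cM_k|\ge|S_k|/4$.

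Suppose that some pairs $(v,k)$, with $v\in\Gamma$ and $k>R_0$, are declared \emph{active}. An active pair proposes the edges $\{vy,vy'\}$ with $\{y,y'\}\in\cM_k$; we say that they have centre $v$ and radius $k$. An active pair $(v',k')\ne(v,k)$ \emph{blocks} a point $y\in vS_k$ for $(v,k)$ if
\[
k'\le k,\qquad d(v',y)=k',\qquad(v|v')_y\ge k'-R .
\]
In this case
\begin{equation}\label{block}
0\le d(v,v')-(k-k')\le2R .
\end{equation}
Let $G$ be the graph on $\Gamma$ formed by the proposed edges with no blocked endpoint; a priori it may have multiple edges. Let $G_n$ be the subgraph induced on $B_n$.

\begin{Lemma}\label{lem:forest}
\begin{enumerate}
\item[(a)] $G$ is a forest. A simple path $y_0,y_1,\dots$ in $G$ satisfies $d(y_i,y_j)\ge|i-j|$, and it stays in every ball containing its two ends.
\item[(b)] An edge of $G_n$ with centre $v$ and radius $k$ has $|v|\le n-k+2R$. The graph $G_n$ is determined by the active pairs with $|v|\le n-k+4R$.
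\end{enumerate}
\end{Lemma}

\begin{proof}
(a) Let $z\in\Gamma$, and let $\{y,y'\}$ be an edge with centre $v$, radius $k$ and $d(z,y')\le d(z,y)$. Both $(z|y')_y$ and $(y'|v)_y$ are at least $d(y,y')/2\ge k-R_0$. So $(z|v)_y\ge k-R_0-\delta$. A second such edge at $y$ would come from another active pair $(v',k')$, and we would have $(v|v')_y\ge\min(k,k')-R$. Then one of the two edges would be blocked.

Thus at most one edge joins $y$ to a vertex which is no farther from $z$. So $d(z,\cdot)$ has no weak local maximum on a cycle, or at an interior vertex of a simple path. All the assertions follow; for the distance estimate take $z=y_i$.

(b) Since $(y|y')_v\le R_0$, one endpoint, say $y$, has $(e|y)_v\le R$. Then $n\ge|y|\ge|v|+k-2R$. The second statement follows from this and \eqref{block}.
\end{proof}

\subsection{Time delays}
Assume from now on that $\Gamma$ does not have property (T). By the theorem of Connes and Weiss \cite{CW80} (see \cite[Thm.~6.3.4]{BHV} and its proof), there is a weakly mixing p.m.p.\ action on a space $(Z,\zeta)$, with sets $Z_j$ of measure $1/2$ such that $\zeta(gZ_j\triangle Z_j)\to0$ for every $g$. We let $\Gamma$ act diagonally on $Z^L$.

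\begin{Lemma}\label{lem:delay}
Given positive integers $L,q,\Delta_0$ and $\eta>0$, there is a function $\varphi$ on $Z^L$ with at most $2^L$ values, all of the form $\Delta_0+qi$ with $i\ge0$, such that the functions
\[
W_j(z)=\sum_{v\in\Gamma}\frac{1}{|S_{|v|}|}\,\one\big[\varphi(v^{-1}z)<\varphi(z),\ \ |v|=\varphi(z)-\varphi(v^{-1}z)+j\big]
\]
satisfy $\int W_0\ge L/4-\eta$, and $\max_{0\le j\le2R}W_j\le L$ outside a set of measure $\eta$.
\end{Lemma}

\begin{proof}
Let $\sigma_t$ denote the average over $S_t$. The action on $Z^L$ is weakly mixing, so $\sigma_tf\to\int f$ in $L^1$ by Theorem \ref{thm:erg}. Fix a small $\eta'>0$. We choose in turn $b_1,\Delta_1,\dots,b_L,\Delta_L$, where $b_i(z)=\one_{Z_{j(i)}}(z_i)$ and $\Delta_i$ is a multiple of $q$, subject to the following conditions.
\begin{itemize}
\item For $i>1$, $\|vb_i-b_i\|_1\le\eta'$ whenever $|v|\le2\Delta_{i-1}$.
\item $\Delta_i>2(\Delta_1+\dots+\Delta_{i-1}+2R)$.
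\item $\|\sigma_t\one[(b_1,\dots,b_i)=\beta]-2^{-i}\|_1\le\eta'$ for all $t\ge\Delta_i/2$ and $\beta\in\{0,1\}^i$.
\end{itemize}
Put $b=(b_1,\dots,b_L)$ and $\varphi=\phi(b)$, where $\phi(\beta)=\Delta_0+\sum_i\Delta_i\beta_i$. On the set $\{b=\beta\}$,
\[
W_j=\sum_{\beta':\ \phi(\beta')<\phi(\beta)}\sigma_{\phi(\beta)-\phi(\beta')+j}\one[b=\beta'].
\]
Let $i$ be the last index at which $\beta$ and $\beta'$ differ. Then $\phi(\beta')<\phi(\beta)$ means that $\beta_i=1$. In that case the radius $\phi(\beta)-\phi(\beta')+j$ lies in $[\Delta_i/2,2\Delta_i]$. At such radii the first $i$ bits are equidistributed and the later bits are almost invariant. So the corresponding term differs from $2^{-i}$ by at most $L\eta'$ in $L^1(\{b=\beta\})$.

Each $i$ with $\beta_i=1$ arises from exactly $2^{i-1}$ words $\beta'$. Therefore $\|W_j-\frac12\sum_ib_i\|_1\le4^LL\eta'$. The function $\frac12\sum b_i$ has mean $L/4$ and is at most $L/2$. The lemma follows when $\eta'$ is small.
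\end{proof}

\subsection{Construction of the action}
We use constants $0<\eps\le\theta\le1$, to be fixed in terms of $(\Gamma,S)$, first $\theta$ and then $\eps$. Choose $k_0>R_0$ such that
\begin{equation}\label{k0}
\sum_{k\ge k_0}|B_{n-k+4R}|\le\eps|B_n|\qquad\text{for all }n ,
\end{equation}
where balls of negative radius are empty. Put $L_m=\lceil2^m/\eps\rceil$ and $\alpha_m=\theta/L_m$, so that $\sum_{m\ge1}\alpha_m\le\eps$. Let $(r_m)$ take every non-negative integer value infinitely often.

Choose functions $\varphi_m$ inductively by Lemma \ref{lem:delay}, with $L=L_m$ and $\eta=4^{-L_m}/100$. We require the values of $\varphi_m$ to be congruent to $r_m$ modulo $m!$, and to exceed $k_0$, $m$ and all values of $\varphi_{m-1}$. One more lower bound is imposed in the proof of Lemma \ref{lem:wm}.

Let $\Omega=\prod_m(Z^{L_m}\times\{0,1\}^\Gamma)$, with coordinates $(z_m,\xi_m)$ and the product measure, where the $\xi_m(v)$ are independent and equal $1$ with probability $\alpha_m$. The action on $\Omega$ is weakly mixing. Write $\varphi_m(v)=\varphi_m(v^{-1}z_m)$. Declare $(v,\varphi_m(v))$ active, \emph{at level $m$}, if $\xi_m(v)=1$. This defines a forest $G$, equivariantly.

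Given $\omega\in\Omega$, colour the components of $G$ by independent fair bits, and let $\chi\in\{0,1\}^\Gamma$ be the resulting colouring of the vertices. The law $\mu$ of $(\omega,\chi)$ on $X=\Omega\times\{0,1\}^\Gamma$ is invariant. Let $\cP$ be the partition according to $\chi(e)$.

\begin{Lemma}\label{lem:wm}
If the values of the $\varphi_m$ grow fast enough, the action on $X$ is weakly mixing.
\end{Lemma}

\begin{proof}
After choosing $\varphi_m$, with largest value $k^*$, we choose a large $\ell_m$ and some $g_m\in S_{\ell_m}$. We then require $\varphi_{m+1}>\ell_m+2m+R_0$.

Let $a,b\in B_m$. By Lemma \ref{lem:forest}(a), a simple path in $G$ from $a$ to $g_mb$ stays within $\ell_m+2m$ of $a$. An edge of radius $k$ has length at least $2k-2R_0$, so the path uses only levels up to $m$. Hence it satisfies $|i-j|\le d(y_i,y_j)\le2k^*|i-j|$.

By the Morse lemma, there is then a constant $D$, independent of $\ell_m$, such that each point of a fixed geodesic from $a$ to $g_mb$ lies within $D$ of some $v$ with $\xi_l(v)=1$ for some $l\le m$. For points more than $2D$ apart these events are independent, and they have the same probability, which is less than $1$. So we can choose $\ell_m$ such that, with probability at least $1-1/m$, no component of $G$ meets both $B_m$ and $g_mB_m$.

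Let $f,f'$ be bounded functions of $\omega$ and of finitely many colours, with zero conditional expectation given $\omega$. For large $m$, the functions $g_mf$ and $f'$ are conditionally independent given $\omega$ on the event just described. So $\langle g_mf,f'\rangle\to0$. By density, this holds for all $f,f'\in L^2(X)\ominus L^2(\Omega)$. That space therefore contains no non-zero finite-dimensional invariant subspace. Since $\Omega$ is weakly mixing, so is $X$.
\end{proof}

\subsection{Counting edges}
Let $\rho_n\in[0,1]$ be the number of edges of $G_n$ divided by $|B_n|$.

\begin{Lemma}\label{lem:edges}
If $\theta$ is small enough in terms of $(\Gamma,S)$, then for all $n$ and $m$
\[
\EE\,\rho_n\le C\eps,\qquad\EE\,\rho_{\varphi_m(e)}\ge\frac{\theta}{40c^3}.
\]
\end{Lemma}

\begin{proof}
By Lemma \ref{lem:forest}(b), the expected number of edges of $G_n$ is at most
\[
\sum_k\Pr[(e,k)\text{ is active}]\;|S_k|\,|B_{n-k+2R}|\le C\lambda^n\sum_m\alpha_m .
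\]
This gives the first bound.

For the second, condition on $z_m$, and let $W_j$ be the functions attached to $\varphi_m$. Call $v$ \emph{good} if $W_j(v^{-1}z_m)\le L_m$ for $0\le j\le2R$. Let $v$ be good, put $k=\varphi_m(v)$, and condition also on $\xi_m(v)=1$.

A pair $(v',k')$ blocks points for $(v,k)$ only if $k'\le k$ and \eqref{block} holds. It then blocks at most $|S_{k'}|\le C|S_k|/|S_{d(v,v')}|$ points. We bound the expected sum of $1/|S_{d(v,v')}|$ over the active pairs $(v',k')\neq(v,k)$ which satisfy these two conditions.
\begin{itemize}
\item Pairs of level $m$ with $k'<k$ contribute $\alpha_m\sum_{j=0}^{2R}W_j(v^{-1}z_m)\le(2R+1)\theta$.
\item Pairs of level $m$ with $k'=k$ contribute at most $(2R+1)\alpha_m$.
\item Pairs of level $l<m$ contribute at most $\alpha_l\sum_{k'}\Pr[\varphi_l=k'](2R+1)=(2R+1)\alpha_l$, since the levels are independent.
\end{itemize}
Higher levels have $k'>k$. So the expected number of blocked points is at most $C(\theta+\eps)|S_k|\le 2C\theta|S_k|$. We fix $\theta$ so that this is at most $|S_k|/8$. Then on average at least $|S_k|/8$ of the edges proposed by $(v,k)$ belong to $G$.

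Put $n=\varphi_m(e)$. If $v\neq e$ and $|v|+k=n$, then these edges lie in $B_n$, and $|S_k|\ge c^{-3}|B_n|/|S_{|v|}|$. Summing over such good $v$ and averaging over $z_m$, we get
\[
\EE\,\rho_{\varphi_m(e)}\ge\frac{\alpha_m}{8c^3}\ \EE\sum_{v\ne e\text{ good}}\frac{\one[\,|v|=\varphi_m(e)-\varphi_m(v)\,]}{|S_{|v|}|}.
\]
Without the restriction to good $v$, the last expectation would be $\int W_0\ge L_m/4-\eta$. The radius $|v|$ takes at most $4^{L_m}$ values, and each $v$ fails to be good with probability at most $\eta$. So the restriction costs at most $4^{L_m}\eta=1/100$. The expectation is therefore at least $L_m/5$, and $\alpha_mL_m=\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:div}]
Let $J_n=I(B_n)/|B_n|$, and let $\cG_n$ be the partition of $X$ according to the graph $G_n$. By Lemma \ref{lem:forest}(a), two points of $B_n$ are connected in $G$ exactly when they are connected in $G_n$, and $G_n$ has $(1-\rho_n)|B_n|$ components. So the conditional information of $\cP^{B_n}$ given $\cG_n$ equals $(1-\rho_n)|B_n|\log2$. By Lemma \ref{lem:forest}(b) and \eqref{k0}, $\cG_n$ has at most $2^{\eps|B_n|}$ atoms. Using Lemma \ref{lem:edges}, and Lemma \ref{lem:info}(b) for the partition $\cG_n$, we obtain
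\begin{equation}\label{bounds}
\int J_n\,d\mu\ge(1-C\eps)\log2,\qquad J_n\le(1-\rho_n+\eps)\log2+\text{a null sequence}.
\end{equation}

Fix an arithmetic progression. Passing to a subprogression, we may assume that its difference is a multiple of $p$. All limits in $n$ are now taken along it. The action is weakly mixing, so $\Gamma_0$ acts ergodically. By Theorem \ref{thm:conv}(a) and \eqref{bounds}, $J_n$ converges in $L^1$ to a constant which is at least $(1-C\eps)\log2$. Hence
\[
\limsup_nJ_n\ge(1-C\eps)\log2\quad\text{almost everywhere.}
\]
For infinitely many $m$, all values of $\varphi_m$ lie in the progression. Lemma \ref{lem:edges} and Fatou's lemma then give $\EE\limsup_n\rho_n\ge\theta/(40c^3)$. By \eqref{inv}, $\liminf_nJ_n$ is $\Gamma_0$-invariant, hence constant. So \eqref{bounds} yields
\[
\liminf_nJ_n\le\Big(1+\eps-\frac{\theta}{40c^3}\Big)\log2\quad\text{almost everywhere.}
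\]
For small $\eps$ these two bounds differ by a number $\gamma>0$, independent of the progression. This proves the theorem for balls.

For spheres take $\cQ=\cP^{B_t}$, so that $I_\cQ(S_n)=I_\cP(S_nB_t)$. We have $B_{n+t}\setminus B_{n-1}\subset S_nB_t\subset B_{n+t}$. By Lemma \ref{lem:info}(b), $I_\cQ(S_n)/|B_{n+t}|$ differs from $J_{n+t}$ by at most $C\lambda^{-t}$ plus a null sequence. If $C\lambda^{-t}<\gamma/3$, it therefore diverges almost everywhere along every progression. By \eqref{count}, so does $I_\cQ(S_n)/|S_n|$.
\end{proof}

\end{document}
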